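# Physical modes, inertial manifolds and the extensivity of dissipative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tangent space of the one-dimensional Kuramoto-Sivashinsky equation of size $L$ splits, over the whole global attractor, into $N\le CL(\ln L)^{7/6}$ modes and a hyperbolically isolated remainder. These modes are tangent to an inertial manifold of dimension $N$. The bound is optimal up to the logarithm, whereas earlier rigorous bounds were superlinear powers of $L$. For the complex Ginzburg-Landau equation, in contrast, any such splitting over the global attractor requires at least $cL^{5/4}$ modes.

---

Dissipative partial differential equations that sustain spatiotemporal chaos [1] have infinitely many degrees of freedom, but finitely many may suffice to describe their long-time dynamics. For the Kuramoto-Sivashinsky (KS) and complex Ginzburg-Landau (CGL) equations, these are coordinates on an inertial manifold [2]. Yang, Takeuchi, Ginelli, Chaté and Radons [3] found numerically that covariant Lyapunov vectors separate into "physical" modes, whose number grows linearly with the system size $L$, and strongly damped "isolated" modes. They conjectured that the physical modes span the tangent space of an inertial manifold. Later numerical and heuristic work supports this picture [4].

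Rigorous results have stayed far from it. The smallest bound known to us for the dimension of a KS inertial manifold is $CL^{1.64}(\ln L)^{0.2}$, due to Temam and Wang [5]. Estimates on the size of solutions have improved since then [6,7], but they cannot make the classical construction extensive. That construction needs the spacing of the linear eigenvalues, of order $k^3/L$ at wavenumber $k$, to exceed the Lipschitz constant of the nonlinearity. Even for amplitudes of order one, this forces a dimension of order at least $L^{4/3}$.

In this Letter, we prove the conjecture for the KS equation up to a logarithmic factor in the dimension. The spectral gap is replaced by a monotonicity property of high wavenumbers, which holds even when the nonlinearity is far larger than the level spacing. We then show that the corresponding statement is false for the CGL equation.

We begin with the KS equation for a real, $L$-periodic field of zero mean,
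$$\partial_tu=-\partial_x^2u-\partial_x^4u-u\,\partial_xu,\qquad L\ge2. \tag{1}$$
It has a compact global attractor $\mathcal A$ of smooth functions [8]. A continuous splitting $E\oplus F$ of the tangent space over an invariant set is *dominated* if $E$ is finite-dimensional and invariant, $F$ is forward invariant, and for some $K,\gamma>0$
$$\frac{\|f(t_2)\|}{\|f(t_1)\|}\le Ke^{-\gamma(t_2-t_1)}\frac{\|e(t_2)\|}{\|e(t_1)\|},\qquad t_1\le t_2, \tag{2}$$
for all nonzero tangent solutions $e\in E$, $f\in F$. This excludes tangencies and strictly orders the finite-time Lyapunov exponents over long enough windows, which are the two criteria of isolation used in Ref. [3].

**Theorem 1.** *There is an absolute constant $C$ such that, for every integer $n\ge CL(\ln L)^{7/6}$:*

*(i) Equation (1) has a dominated splitting $E_n\oplus F_n$ over $\mathcal A$ with $\dim E_n=2n$.*

*(ii) It has an inertial manifold $\mathcal M\supset\mathcal A$, which is a $C^1$ and globally Lipschitz graph over the first $n$ sines and cosines. Its tangent space at each point of $\mathcal A$ is $E_n$.*

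As usual, $\mathcal M$ is invariant and exponentially attracting for the equation truncated outside an absorbing set. Every inertial manifold contains the unstable manifold of $u=0$, of dimension at least $L/\pi-2$, so only the logarithm could be improved.

The theorem combines two statements. For $M\ge1$, let $G$ be smooth, with $G'$ compactly supported, $|G'|\le2M$, and $G(u)=u^2/2$ for $|u|\le M$.

**Proposition 1.** *If $u\,\partial_xu$ is replaced by $\partial_xG(u)$ in (1), conclusions (i) and (ii) hold for every $n\ge CL\,[M\ln^2(ML)]^{1/3}$.*

**Proposition 2.** *On $\mathcal A$, $|u|\le C(\ln L)^{3/2}$.*

Taking $M=1+\sup_{\mathcal A}|u|$ gives Theorem 1. Throughout, $C$ and $c$ are absolute positive constants. The constant $K$ may depend on $n$, $L$ and $M$, but never on the solution.

To prove Proposition 1, write $u=h_x$, so that $h_t+h_{xx}+h_{xxxx}+G(h_x)=0$. Set $k=(2n+1)\pi/L$ and rescale $x$ by $k$ and $t$ by $k^4$. The period becomes $\mathcal L=(2n+1)\pi$. Both tangent vectors and differences of solutions then obey $\mathcal Dv=0$, where
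$$\mathcal D=\partial_t+\partial_x^4+\epsilon\,\partial_x^2+b(x,t)\,\partial_x,\qquad \epsilon=k^{-2},\quad |b|\le\kappa=2M/k^3. \tag{3}$$
The hypothesis on $n$ makes $\epsilon$ and $\kappa\ln^2\mathcal L$ smaller than any prescribed absolute constant. We use nothing about $b$ except that it is real, measurable and bounded by $\kappa$.

Let $H$ be the real periodic space $H^1$, with norm $\|\cdot\|$. Let $P$ project on wavenumbers $|q|<1$, and $Q=1-P$. Thus $\dim PH=2n+1$. We call $v\in C([t_0,T];H)$ a *path* if $\mathcal Dv=\xi$ with $\|\xi(t)\|_2\le\eta\|v(t)\|$. The number $\eta\le1$ will depend only on $n$. The energy estimate gives
$$\|v(t')\|\le K\|v(t)\|\quad\text{for }0\le t'-t\le1. \tag{4}$$

**Lemma.** *Let $\lambda_\pm=1-\epsilon\pm C\kappa\in[\frac12,2]$. Every path satisfies, for $t_0\le t_1\le t_2\le T$:*

*(a) If $v(t_0)\in PH$, then $\|v(t_2)\|\ge K^{-1}e^{-\lambda_+(t_2-t_1)}\|v(t_1)\|$.*

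*(b) If $v(T)\in QH$, then $\|v(t_2)\|\le Ke^{-\lambda_-(t_2-t_1)}\|v(t_1)\|$.*

*(c) If both conditions hold, then $v=0$.*

For second-order equations, such statements come from Sturm's zero number [9], which is unavailable here. We instead change variables, in the spirit of Ref. [10], but adapt the change to each individual solution. The device for doing so is borrowed from the similarity principle for generalized analytic functions [11].

*Proof.* Put $b=\xi=0$ outside $[t_0,T]$ and continue $v$ to all later times. If $v(t_0)\in PH$, continue it also to all earlier times within $PH$.

Let $\varphi(x,t)$ be complex and periodic in $x$, with $p=\varphi_x$ and $\delta=\sup_t\|p(t)\|_{C^2}$ small. Define a comparison wave and its residual by
$$\psi=e^{ix+\varphi}=\rho e^{iy},\qquad y=x+\operatorname{Im}\varphi,\qquad R=\mathcal D\psi/\psi .$$
The map $x\mapsto y$ is a diffeomorphism of the circle with derivative close to one. Write $v=\rho\,g(y,t)$ and set
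$$w=g+g_{yy},\qquad a=(g-ig_y)e^{-iy},\qquad J=\int(g^2-g_y^2)\,dy .$$
Then $|a|^2=g^2+g_y^2$ and $|a_y|=|w|$. Because $\mathcal L$ is an odd multiple of $\pi$, the envelope $a$ is antiperiodic. Wirtinger's inequality therefore gives
$$\|a\|_2\le\mathcal L\|w\|_2. \tag{5}$$

By the chain rule, $\rho^{-1}\mathcal Dv=g_t+\sum_{j=0}^4c_j\partial_y^jg$ with real coefficients. Here $c_4-1$, $\partial_yc_4$, $c_3$ and $c_2$ are $O(\delta+\epsilon)$. Inserting $g=e^{iy}$ shows that $c_1=c_3+\operatorname{Im}R$ and $c_0=c_2-c_4+\operatorname{Re}R$. Hence
$$\xi/\rho=g_t+[c_4(\partial_y^2-1)+c_3\partial_y+c_2]\,w+\operatorname{Re}(Rae^{iy}).$$
Since $\dot J=2\int wg_t\,dy$, one integration by parts yields
$$\dot J\ge\|w\|_2^2-2\|w\|_2\,\|\operatorname{Re}(Rae^{iy})-\xi/\rho\|_2. \tag{6}$$

We cannot make $R$ vanish, because $b$ scatters wavenumber $1$ resonantly into $-1$. But we can make it harmless for the given $v$. Let $\chi$ be a Schwartz function of integral one, with Fourier transform supported in $[-\frac14,\frac14]$. Using convolution in $x$, put
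$$\Theta=\chi*\theta,\qquad\theta=\frac{\bar a^2}{|a|^2+\mathcal L^{-3}\|a\|_2^2},$$
with $\Theta=0$ at times when $v$ is zero or undefined. Since $|\theta|\le1$ and $|\bar a-\theta a|\le\mathcal L^{-3/2}\|a\|_2$, we have
$$|\bar a(x)-\theta(x')a(x)|\le\mathcal L^{-3/2}\|a\|_2+2|a(x)-a(x')| .$$
Integrating against $|\chi(x-x')|$ and using (5) gives $\|\bar a-\Theta a\|_2\le C\|w\|_2$. We shall find $\varphi$ and $r(x,t)$ such that
$$R=r-\bar r\,e^{-2iy}\,\Theta,\qquad|r|\le C\kappa. \tag{7}$$
With this choice, $\operatorname{Re}(Rae^{iy})=\operatorname{Re}[\bar re^{-iy}(\bar a-\Theta a)]$, whose $L^2$ norm is at most $C\kappa\|w\|_2$.

To solve (7), expand
$$R=\varphi_t+1-\epsilon+\sigma(-i\partial_x)\varphi+\mathcal N,\qquad\sigma(q)=q(q+2)(q^2+2q+2-\epsilon).$$
Here $\mathcal N$ is the sum of $b(i+p)$ and a polynomial in $p,p_x,p_{xx}$ without constant or linear terms. Let $\Pi$ be a smooth Fourier multiplier equal to one for $|q+2|\le\frac18$ and to zero for $|q+2|\ge\frac14$. Given a bounded function $Y(x,t)$, set $r=\Pi Y$ and solve
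$$\varphi_t+1-\epsilon+\sigma(-i\partial_x)\varphi=r-Y. \tag{8}$$
Modes with $\sigma>0$ are integrated from $t=-\infty$, and those with $\sigma<0$ from $t=+\infty$. The mode $q=-2$ is zero, and the mean is integrated from $t=0$.

On a dyadic shell $|q|\simeq\lambda$ within the support of $1-\Pi$, the symbol $\sigma$ has size $\lambda+\lambda^4$ and obeys the corresponding derivative bounds. The shell's contribution to the kernel for $\partial_x^j\varphi$ thus has $L^1_x$ norm at most $C\lambda^je^{-c(\lambda+\lambda^4)|t|}$. We integrate over $t$ and sum over $\lambda\ge c/\mathcal L$. For $j=1,2,3$, this shows that $p$, $p_x$ and $p_{xx}$ are space-time convolutions of $Y$ with kernels of $L^1$ norm at most $C\ln\mathcal L$.

By (8), the identity in (7) holds whenever $Y$ is a fixed point of
$$Y\mapsto\mathcal N+\bar r\,e^{-2iy}\Theta. \tag{9}$$
Consider the convex, weak-\* compact set defined by $\|\Pi Y\|_\infty\le C_1\kappa$ and $\|Y\|_\infty\le C_2\kappa$. Here $C_1=3\|\Pi\|_{\infty\to\infty}$ and $C_2=2+\|\chi\|_1C_1$. On this set $\delta\le C\kappa\ln\mathcal L$, so the smallness of $\kappa\ln^2\mathcal L$ gives
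$$|\mathcal N|\le\kappa(1+\delta)+C\delta^2\le2\kappa .$$
The function $\bar re^{-2ix}\Theta$ has wavenumbers in $[-\frac12,\frac12]$, and is therefore annihilated by $\Pi$. The commutator of $\Pi$ with the remaining factor $e^{-2i\operatorname{Im}\varphi}$ has norm at most $C\delta$. Thus, at each time,
$$\|\Pi(\bar re^{-2iy}\Theta)\|_\infty\le C\delta\|r\|_\infty. \tag{10}$$
It follows that (9) maps the set into itself. Weak-\* convergence of $Y$ implies locally uniform convergence of $\varphi,p,p_x,p_{xx}$, and bounded pointwise convergence of $\Theta$. The map is therefore weak-\* continuous, and the Schauder-Tychonoff theorem provides a fixed point. Both $\varphi$ and, after its initial time, $v$ have one time derivative and four space derivatives in $L^2_{\rm loc}$. This justifies (6) by mollification.

At times when $b=0$, Eqs. (9) and (10) give
$$\|Y(t)\|_\infty\le C\|\mathcal N(t)\|_\infty\le C\delta\|p(t)\|_{C^2}.$$
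The kernel bound then shows that $\limsup_{|t|\to\infty}\|p(t)\|_{C^2}$ is at most $C\delta\ln\mathcal L<1$ times itself. Hence $p\to0$ as $t\to\pm\infty$.

Let $-\Gamma(t)$ be the spatial mean of $\operatorname{Re}\varphi$, and put $I=e^{2\Gamma}\|v\|^2$. By (8), $\lambda_-\le\dot\Gamma\le\lambda_+$. Up to factors $K$, the quantity $I$ equals $\|a\|_2^2$. For small enough $\eta$, Eqs. (5)–(7) give
$$\dot J\ge I/K,\qquad|J|\le KI. \tag{11}$$
As $t\to\pm\infty$, we have $e^{-2\Gamma}J=\int(v^2-v_x^2)\,dx+o(\|v\|^2)$. The leading form is positive definite on $PH$ and negative definite on $QH$.

In case (a), therefore, $J\ge0$ at all times. By (4) and (11),
$$KI(t_2)\ge J(t_2)\ge K^{-1}\!\int_{t_1-1}^{t_1}I\,dt\ge K^{-1}I(t_1).$$
In case (b), $J\le0$ at all times. So $\int_{t_1}^\infty I\,dt\le KI(t_1)$, and (4) gives $I(t_2)\le KI(t_1)$. In case (c), $J$ vanishes identically, and so does $v$. ∎

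The Lemma tolerates small forcing, and this robustness implies domination, as in Mañé's classical argument [12]. Fix $b$. Let $v$ be a path on $[t_0,t]$ with $v(t_0)\in PH$, and let $f$ solve $\mathcal Df=0$ on $[t,T]$ with $f(T)\in QH$. We claim that
$$\|v(t)\|+\|f(t)\|\le K\|v(t)-f(t)\|. \tag{12}$$
To see this, set $b=0$ after $T$ and continue $v$ without forcing. For $t'\in[t,t+1]$, the function $v+(t'-t)(f-v)$ has forcing $f-v$. If $\|v(t)-f(t)\|/\|v(t)\|$ were sufficiently small, (a) and (4) would make this function a path. It would join $v$ to $f$, and hence $PH$ to $QH$, contradicting (c).

Now let $e$ and $f$ be unforced solutions with $e(t_0)\in PH$, $f(T)\in QH$ and $\|e(t_1)\|=\|f(t_1)\|=1$. Define $\omega(t)$ to be zero before $t_1$, to be $\gamma(t-t_1)$ on $[t_1,t_1+1]$, and to be $\gamma e^{\gamma(t-t_1-1)}$ afterwards. By (12), $\|e+\omega f\|\ge(\|e\|+\omega\|f\|)/K$. Together with (a) and (4), this bounds the forcing $\dot\omega f$ of $e+\omega f$ by $K\gamma\|e+\omega f\|$. For small $\gamma$, then, $e+\omega f$ is a path. Applying (12) to this path and to the solution $\omega(t_2)f$ gives
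$$\omega(t_2)\|f(t_2)\|\le K\|e(t_2)\|.$$
This is (2) for $t_1+1\le t_2\le T$. Shorter intervals are covered by (a) and (4).

Let $E_t^{t_0}$ be the image of $PH$ under the evolution from $t_0$ to $t$. Let $F_t^T$ be the preimage of $QH$ under the evolution from $t$ to $T$. By (a), the first space has dimension $2n+1$, and the second has codimension at most $2n+1$. By (12), they are complementary, and are graphs of slope at most $K$ over $PH$ and $QH$, respectively. The graph operators satisfy
$$\operatorname{dist}(E_t^{t_0},E_t^{t-\tau})+\operatorname{dist}(F_t^T,F_t^{t+\tau})\le Ke^{-\gamma\tau} \tag{13}$$
whenever $t_0\le t-\tau$ and $T\ge t+\tau$.

For the first term, take a solution $e$ issued from $PH$ at $t_0$, and decompose $e(t-\tau)$ along $PH\oplus F_{t-\tau}^t$. By (12) and (2), the second component has norm at most $Ke^{-\gamma\tau}\|e(t)\|$ at time $t$, when it lies in $QH$. For the second term, take $f\in F_t^T$ and $f'\in F_t^{t+\tau}$ with equal $Q$ components. Then $e=f-f'$ starts in $PH$. Inserting (2) into $\|e(t+\tau)\|\le\|f(t+\tau)\|+\|f'(t+\tau)\|$ gives $\|e(t)\|\le Ke^{-\gamma\tau}(\|f(t)\|+\|f'(t)\|)$.

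The limits $t_0\to-\infty$ and $T\to\infty$ thus exist uniformly in $b$. They define a continuous invariant splitting that obeys (2) and (12). Constants are solutions and belong to $E$, so passing to $\delta u=v_x$ leaves $\dim E_n=2n$. Inequality (2) survives this step: choose the representative of $e$ with zero mean at time $t_2$, and note that $\|f\|\le K\|f_x\|_2$ by (12). This proves (i).

For (ii) we use Hadamard's method [13]. Let $S_t$ be the nonlinear semiflow for $h$, and put $\mathcal M_T=S_T(PH)$. By (a), (4) and (12), the map $PS_T:PH\to PH$ is bi-Lipschitz, and so it is onto by invariance of domain. Hence $\mathcal M_T$ is the graph of a map $\Phi_T:PH\to QH$, with Lipschitz constant at most $K$. Duhamel's formula also gives $\|\Phi_T\|\le K$, because $G$ is bounded and all modes of $QH$ are damped.

Given any $h_0$, compare its trajectory with the one that starts in $PH$ and has the same $P$ component at time $T$. Their difference $v$ ends in $QH$. By (12), $\|v(0)\|\le K\|Qv(0)\|=K\|Qh_0\|$. Then (b) gives
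$$\|QS_Th_0-\Phi_T(PS_Th_0)\|\le Ke^{-T/2}\|Qh_0\|. \tag{14}$$
Taking $h_0\in\mathcal M_{T'}$ shows that $\Phi_T$ converges uniformly and exponentially to a Lipschitz map $\Phi$. Its graph $\mathcal M$ is forward invariant. By (14), it attracts bounded sets exponentially and contains the attractor.

By approximation from $\mathcal M_T$, estimate (a) holds for differences of trajectories on $\mathcal M$. So $S_t$ is bi-Lipschitz on $\mathcal M$, and is again onto. By (13), the direction of any chord of $\mathcal M$ lies within $Ke^{-\gamma\tau}$ of the space $E_t^{t-\tau}$ associated with its two trajectories. When the endpoints merge, their histories on $[t-\tau,t]$ merge by (a), and this space tends to that of the linearized equation. Letting $\tau\to\infty$ shows that $\mathcal M$ is $C^1$ with tangent space $E$. Finally, $S_t$ commutes with the addition of constants, so $\Phi$ does not depend on the mean of $h$. Differentiating in $x$ gives the required manifold for $u$. This proves Proposition 1. ∎

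It remains to bound the amplitude. Polylogarithmic velocity bounds on the real line are announced in a recent preprint [7]. We have not seen its precise statements or proofs, and we claim no priority for Proposition 2. We give a proof so that Theorem 1 is self-contained. It rests on two ideas from works cited in that preprint. One is to test the energy balance against a function of $h$ [14]. The other is that a Hamilton-Jacobi equation with bounded forcing produces only logarithmically large velocities [15].

Let $M=\sup_{\mathcal A}|u|$, which we may assume to be at least one. Write $u=MU(M^{1/3}x,M^{4/3}t)$ and $U=h_x$. The period is now $L'=M^{1/3}L$, and
$$h_t+\tfrac12h_x^2+\mu h_{xx}+h_{xxxx}=0,\qquad\mu=M^{-2/3},\quad|U|\le1,$$
for all $t\in\mathbb R$. Duhamel's formula over unit time intervals bounds each derivative of $U$ by an absolute constant.

Fix $x_0$, $T$ and $s\ge1$. For $\tau=T-t\ge1$, set
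$$\Psi=h+\frac{(x-x_0)^2}{2\tau},\qquad V=\Psi_x,\qquad\Sigma=\mu V_x+V_{xxx}.$$
With $D_t=\partial_t-\tau^{-1}(x-x_0)\partial_x$, the equation becomes
$$D_t\Psi=-\tfrac12V^2-\Sigma+\mu/\tau,\qquad D_tV=V/\tau-VV_x-\Sigma_x .$$
Let $\langle\cdot\rangle$ denote the average over $x\in\mathbb R$ with weight proportional to $e^{-\Psi/s}$. Integration by parts takes the form $\langle B_x\rangle=\langle BV\rangle/s$. Put $m=\frac12\langle V^2\rangle$, $m_j=\langle V^j\rangle$ and $D=\langle V_{xx}^2\rangle$. We have
$$\dot m=\langle VD_tV\rangle+s^{-1}\operatorname{Cov}\!\left(\tfrac12V^2,\tfrac12V^2+\Sigma\right).$$
Integrating by parts and dropping the terms $-\mu m_4/6s^2$ and $-2\mu m^2/s^2$, we obtain
$$\dot m\le\frac{2m}\tau-\frac{m^2}s-\frac{m_4}{12s}-D+\mu\langle V_x^2\rangle+\frac{2\langle VV_xV_{xx}\rangle}s-\frac{\langle V^3V_{xx}\rangle}{2s^2}-\frac{m\langle VV_{xx}\rangle}{s^2}. \tag{15}$$
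The same rule gives three identities:
$$\langle V_x^2\rangle=\frac{m_4}{3s^2}-\langle VV_{xx}\rangle,\qquad3\langle V^2V_x^2\rangle=\frac{m_6}{5s^2}-\langle V^3V_{xx}\rangle,\qquad m_6=5s\langle V^4V_x\rangle .$$
The first implies $\mu\langle V_x^2\rangle\le m_4/3s^2+D/4+2\mu^2m$. The second, together with Young's inequality and $(2m)^3\le m_6$, bounds the last three terms of (15) by $D/4+Cm_6/s^4$. The third gives $m_6\le Csm_4$, because $V_x\le C$. Thus, for $s$ at least an absolute constant $s_0$,
$$\dot m\le2(\tau^{-1}+\mu^2)\,m-m^2/s-D/2. \tag{16}$$
The coefficient $\tau^{-1}+\mu^2$ decreases toward the past, and $m$ is finite at all earlier times. Therefore
$$m\le2s(\tau^{-1}+\mu^2), \tag{17}$$
since a larger value would blow up backward in finite time.

We next compare $h$ with the Hopf-Lax formula
$$\mathcal H_\tau(x_0)=\min_x\left[h(x,T-\tau)+\frac{(x-x_0)^2}{2\tau}\right].$$
Take $s=s_0$ and $Z=\tau^{-1}\int e^{-\Psi/s}dx$. Then
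$$s\dot Z/Z=m+\langle\Sigma\rangle-\mu/\tau,\qquad\langle\Sigma\rangle=(2\mu m+\langle VV_{xx}\rangle)/s .$$
With (16), this gives $\frac d{dt}(s\ln Z+m)\le Cm$. At time $T-1$, we have $s\ln Z\ge-h(x_0,T)-C$. At time $T-\tau$, we have $s\ln Z\le-\mathcal H_\tau(x_0)+C$, because $\Psi$ grows with slope at least one outside $|x-x_0|\le2\tau$. Integrating in time and using (17), we find
$$h(x_0,T)\ge\mathcal H_\tau(x_0)-C(1+\ln\tau+\mu^2\tau).$$

For the opposite inequality, let $\tilde h$ be $h$ mollified in space at scale $r$. Then $|\tilde h-h|\le Cr$, and Jensen's inequality gives $\tilde h_t+\frac12\tilde h_x^2\le C(\mu/r+r^{-3})$. Integrate this along straight lines ending at $(x_0,T)$, and choose $r=\tau^{1/4}+\sqrt{\mu\tau}$. Together, the two bounds read
$$|h(\cdot,T)-\mathcal H_\tau|\le C(\tau^{1/4}+\sqrt{\mu\tau}+\mu^2\tau). \tag{18}$$

Second differences of $\mathcal H_\tau$ with step $\ell$ are at most $\ell^2/\tau$. For $\ell\ge1$, choosing $\tau=\min(\ell^{8/5},\ell/\mu)$ in (18) gives, at every time,
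$$h(x+\ell)+h(x-\ell)-2h(x)\le C(\ell^{2/5}+\sqrt\mu\,\ell^{4/5}+\mu\ell).$$
This bounds the right increment at $x$ from above, and the left one from below, in terms of their mean. So $A(\ell)=\sup_x|h(x+\ell)-h(x)|/\ell$ satisfies
$$A(\ell)\le A(2\ell)+C(\ell^{-3/5}+\sqrt\mu\,\ell^{-1/5}+\mu).$$
Periodicity gives $A(\ell)\le L'/\ell$. After $\lceil\log_2L'\rceil$ doublings, we obtain
$$A(\ell)\le C(\ell^{-3/5}+\vartheta),\qquad\vartheta=\sqrt\mu+\mu\ln L'. \tag{19}$$

Now choose a trajectory and a point $(x_0,t)$ where $|U|\ge\frac12$. Let $\ell$ be a large absolute constant, and suppose that $\vartheta\le\ell^{-3/5}$. Take $s=\ell^{2/5}$ and $\tau=\ell^{8/5}$. By (19),
$$|h(x)-h(x_0)|/s\le C(1+|x-x_0|/\ell),$$
while the quadratic part of $\Psi/s$ is $(x-x_0)^2/2\ell^2$. The normalized weight is therefore at least $c/\ell$ for $|x-x_0|\le1$. Also, $|V|\ge\frac14$ on an interval of length $c$ around $x_0$. Hence $m\ge c/\ell$. But (17) gives $m\le4\ell^{-6/5}$, a contradiction for large $\ell$.

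We conclude that $\vartheta\ge c$. This means $M^{2/3}\le C\ln(M^{1/3}L)$, and so $M\le C(\ln L)^{3/2}$. Proposition 2 and Theorem 1 are proved. ∎

The situation is different for the second model of Ref. [3], the CGL equation with period $L$,
$$\partial_tW=W-(1+i\beta)|W|^2W+(1+i\alpha)\partial_x^2W. \tag{20}$$

**Theorem 2.** *For all real $\alpha,\beta$ there is $c_{\alpha\beta}>0$ such that, for large $L$, every dominated splitting over the global attractor of (20) with $N=\dim E\ge1$ has $N\ge c_{\alpha\beta}L^{5/4}$.*

In particular, normally hyperbolic inertial manifolds of (20) cannot have extensive dimension. The proof compares spectra at different simple solutions, as in Ref. [16], and uses symmetry to identify the modes.

*Proof.* At $W=0$, the Lyapunov exponent of wavenumber $k$ is $1-k^2$. There, $E$ must consist of all wavenumbers up to some $k=2\pi n/L$ in modulus, so that $N=4n+2$. Put $k'=k+2\pi/L$.

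For an allowed wavenumber $0\le q<1$, let $\varrho=1-q^2$. The disk $\{ze^{iqx}:|z|^2\le\varrho\}$ is invariant and lies in the attractor. Its boundary is a plane wave. Over the disk, the tangent dynamics preserves each sector $V_p$ spanned by the wavenumbers $q\pm p$.

The reflection that reverses $V_p$ and fixes the other sectors commutes with the tangent dynamics. A dominated splitting of given dimension is unique [12], so this reflection preserves $E$ and $F$. By continuity, $\dim(E\cap V_p)$ is constant on the disk. Thus a sector lying in $E$, or in $F$, at $W=0$ does so on the plane wave too.

In the frame of the plane wave, the dynamics in $V_p$ is governed by the matrix
$$-(p^2+2i\alpha qp+\varrho)\,\mathbb 1-\begin{pmatrix}d&(1+i\beta)\varrho\\(1-i\beta)\varrho&-d\end{pmatrix},\qquad d=2qp+i(\alpha p^2+\beta\varrho).$$
The exponents are $-p^2-\varrho\pm\operatorname{Re}\zeta$, where $\zeta^2=d^2+(1+\beta^2)\varrho^2$ and $\operatorname{Re}\zeta\ge0$.

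First take $q=0$. The sector $V_0\subset E$ carries the exponent $-2$, while $V_{k'}\subset F$ carries an exponent at least $-k'^2-1$. Domination requires $k'>1$.

For large $L$ we can therefore choose $q\in[\frac14,\frac12]$ with $q<k$. Let $p=k-q$ and $p'=k'+q$. Then $V_p\subset E$ and $V_{p'}\subset F$. Write $\operatorname{Re}\zeta=2qp+\Delta(p)$. The lowest exponent of $V_p$ must exceed the highest one of $V_{p'}$, which reads
$$\Delta(p)+\Delta(p')<k'^2-k^2\le4\pi k'/L. \tag{21}$$
On the other hand,
$$\Delta=\operatorname{Re}(\zeta-d)=(1+\beta^2)\varrho^2\,\frac{\operatorname{Re}(\zeta+d)}{|\zeta+d|^2}\ge0 .$$
At $p'$, we have $\operatorname{Re}(\zeta+d)\ge p'/2$ and $|\zeta+d|\le C_{\alpha\beta}\,p'^2$. Hence $\Delta(p')\ge c_{\alpha\beta}k'^{-3}$. By (21), $k'^4\ge c_{\alpha\beta}L$, which gives the claim. ∎

Several comments are in order. The contrast between the two theorems reflects the nature of the field. For a real field, wavenumbers $k$ and $-k$ are conjugate and form a single ladder of exponents. For a complex field they form two ladders, which a traveling wave shifts against each other by at least an amount of order $k^{-3}$. This exceeds the level spacing $k/L$ until $k$ is of order $L^{1/4}$. Theorem 2 concerns the global attractor, which an inertial manifold must contain. It does not contradict the measurements of Ref. [3], which follow a typical chaotic trajectory.

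Our construction also accounts for the steps of two in the KS Lyapunov spectrum. The splittings are nested by construction, so beyond the threshold each $E_n\cap F_{n-1}$ is an invariant plane, dominated by the earlier modes and dominating the later ones. With $q=2\pi n/L$, parts (a) and (b) of the Lemma place its exponents at
$$q^2-q^4+O\!\left(q(\ln L)^{3/2}+q^3/L\right).$$
This is the quartic law observed in Ref. [3].

Some questions remain open. We have not removed the logarithm: a bound on $|u|$ independent of $L$ would reduce it only to $(\ln L)^{2/3}$. We have not shown that the modes below the threshold are all entangled, nor derived the measured density of about $0.43$ modes per unit length [4]. The angle between $E_n$ and $F_n$, and the rate $\gamma$, are bounded below for each $L$ but not uniformly in $L$.

In summary, the KS equation has a smooth inertial manifold of dimension at most $CL(\ln L)^{7/6}$. Its tangent space is hyperbolically separated from all remaining modes at every point of the attractor. For the CGL equation, any such uniform separation requires a superextensive number of modes. The identification of physical modes with an extensive inertial manifold thus holds up to a logarithm for the first model and fails for the second.

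---

[1] M. C. Cross and P. C. Hohenberg, Rev. Mod. Phys. **65**, 851 (1993).

[2] C. Foias, B. Nicolaenko, G. R. Sell, and R. Temam, J. Math. Pures Appl. **67**, 197 (1988); C. R. Doering, J. D. Gibbon, D. D. Holm, and B. Nicolaenko, Nonlinearity **1**, 279 (1988).

[3] H.-l. Yang, K. A. Takeuchi, F. Ginelli, H. Chaté, and G. Radons, Phys. Rev. Lett. **102**, 074102 (2009).

[4] K. A. Takeuchi *et al.*, Phys. Rev. E **84**, 046214 (2011); H.-l. Yang and G. Radons, Phys. Rev. Lett. **108**, 154101 (2012); X. Ding *et al.*, Phys. Rev. Lett. **117**, 024101 (2016); M. Y. Vinograd and P. Clark Di Leoni, arXiv:2610.41683.

[5] R. Temam and X. Wang, Differential Integral Equations **7**, 1095 (1994). See also M. S. Jolly, R. Rosa, and R. Temam, Adv. Differential Equations **5**, 31 (2000).

[6] F. Otto, J. Funct. Anal. **257**, 2188 (2009); M. Goldman, M. Josien, and F. Otto, arXiv:1503.06059; B. Ingimarson, I. Kukavica, and Q. Xu, arXiv:2611.04134, who prove that eventually $\|u\|_2\le CL^{5/6}$.

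[7] *Polylogarithmic velocity bounds and multiscale stability estimates for the Kuramoto-Sivashinsky equation on the real line*, arXiv:2612.32945.

[8] P. Collet, J.-P. Eckmann, H. Epstein, and J. Stubbe, Commun. Math. Phys. **152**, 203 (1993); J. Goodman, Commun. Pure Appl. Math. **47**, 293 (1994).

[9] S.-N. Chow, K. Lu, and J. Mallet-Paret, Arch. Rational Mech. Anal. **129**, 245 (1995). Inertial manifolds are constructed from the zero number by I. Kukavica, arXiv:2611.39185.

[10] J. Vukadinovic, arXiv:0905.1358; A. Kostianko and S. Zelik, arXiv:1702.08559. The latter also find a contrast between scalar equations and systems on the circle.

[11] I. N. Vekua, *Generalized Analytic Functions* (Pergamon, 1962).

[12] R. Mañé, Ann. Math. **116**, 503 (1982); C. Bonatti, L. J. Díaz, and M. Viana, *Dynamics Beyond Uniform Hyperbolicity* (Springer, 2005), Appendix B.

[13] J. Mallet-Paret and G. R. Sell, J. Amer. Math. Soc. **1**, 805 (1988).

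[14] C. De Lellis, F. Otto, and M. Westdickenberg, Quart. Appl. Math. **62**, 687 (2004); L. Giacomelli and F. Otto, Commun. Pure Appl. Math. **58**, 297 (2005).

[15] K. Khanin, D. Khmelev, and A. Sobolevskiĭ, Contemp. Math. **377**, 161 (2005).

[16] J. Mallet-Paret, G. R. Sell, and Z. Shao, Indiana Univ. Math. J. **42**, 1027 (1993).
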